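\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\HH}{{\mathcal H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Control of wave maps in the optimal time]{Global controllability in the optimal time\\ for wave maps on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that wave maps from the circle to any compact Riemannian manifold can be steered between any two homotopic states of finite energy, by a force supported in an open set $\omega$, in every time exceeding the length of the longest arc that misses $\omega$. This threshold is sharp, and it depends on neither the states nor the target. If the target has finite fundamental group, a force of size $O(1+\sqrt E)$ suffices at energy $E$. For some other targets the force must be exponentially large. The key tool is a characteristic initial value problem that absorbs one of the two families of waves exactly, at a cost linear in the absorbed wave.
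\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

This paper concerns the wave map equation on $\T=\R/2\pi\Z$, driven by a force that acts only on a nonempty open set $\omega\subset\T$,
\begin{align}
\label{wm} \phi_{tt}-\phi_{xx}&=A(\phi)(\phi_t+\phi_x,\phi_t-\phi_x)+\mathbf 1_\omega\,\Pi(\phi)g,\qquad x\in\T,\ 0\le t\le T,\\
\label{data} (\phi,\phi_t)(0)&=\Psi^0\in\HH .
\end{align}
The map $\phi$ takes values in a compact connected Riemannian manifold $N$ of positive dimension and without boundary, isometrically embedded in $\R^d$. The symbols $A(p)$ and $\Pi(p)$ stand for the second fundamental form at $p$ and the orthogonal projection onto $T_pN$. The state space $\HH$ consists of the pairs $\Psi=(\psi,\dot\psi)$ with $\psi\in H^1(\T;N)$, $\dot\psi\in L^2(\T;\R^d)$ and $\dot\psi\in T_\psi N$ almost everywhere.

When $g=0$, solutions are global and conserve the energy
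\begin{equation}\label{energy}
E(\Psi)=\frac12\int_\T|\dot\psi|^2+|\psi_x|^2\,dx .
\end{equation}
A force can change the energy, but it cannot change the free homotopy class of the loop $\phi(t,\cdot)$. Also, its influence travels at unit speed. The time needed for control is therefore at least
\[
L(\omega)=\text{the length of the longest closed arc in }\T\setminus\omega ,
\]
with $L(\T)=0$. For the linear wave equation this is the geometric control time of \cite{BLR}. Coron, Krieger and Xiang \cite{CKX2} proved that any two homotopic states can be joined in a sufficiently long time, which depends on their size. We ask whether one time works for all states, what the least such time is, and how large the force has to be.

A \emph{solution} will be an $N$-valued map in $C([0,T];H^1)\cap C^1([0,T];L^2)$ that satisfies \eqref{wm} in the sense of distributions. A force $g\in L^\infty_tL^2_x([0,T]\times\T)$ \emph{steers} $\Psi^0$ to $\Psi^1$ in time $T$ if \eqref{wm}--\eqref{data} has a solution\footnote{There is at most one, by Lemma \ref{basic}.} with $(\phi,\phi_t)(T)=\Psi^1$. Two states are \emph{homotopic} if their first components are freely homotopic loops. A state is \emph{constant} if its energy is zero.

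\begin{theorem}\label{main}
Let $T>L(\omega)$, and let $\Psi^0,\Psi^1\in\HH$ be homotopic states of energy at most $E$. Then some force $g$ steers $\Psi^0$ to $\Psi^1$ in time $T$, with $\|g\|_{L^\infty_tL^2_x}\le C(N,\omega,T,E)$. If $\pi_1(N)$ is finite, one can arrange that
\begin{equation}\label{cost}
\|g\|_{L^\infty_tL^2_x}\le C(N,\omega,T)\,\big(1+\sqrt E\big).
\end{equation}
\end{theorem}

The bound \eqref{cost} applies, for instance, to the spheres $S^k$ with $k\ge2$, to projective spaces of dimension at least two, and to compact semisimple Lie groups. The next statement shows that the time and the power of $E$ are optimal, and that \eqref{cost} needs some hypothesis on the target.

\begin{proposition}\label{sharp}
\begin{enumerate}
\item[(a)] If $0<T\le L(\omega)$, no force steers a constant state to a different constant state in time $T$.
\item[(b)] A force that steers a state of energy $E$ to a constant state in time $T$ satisfies $\|g\|_{L^\infty_tL^2_x}\ge T^{-1}\sqrt E$.
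\item[(c)] There are a compact $3$-manifold $N$ and null-homotopic states $\Psi_n$, $n\ge1$, of energy $O(n^2)$, such that every force steering $\Psi_n$ to a constant state in time $T$ satisfies $\|g\|_{L^\infty_tL^2_x}\ge T^{-3/2}e^{n}$.
\end{enumerate}
\end{proposition}

The control theory of \eqref{wm} began with Krieger and Xiang \cite{KX}, who treated sphere targets below the energy of the first nontrivial harmonic map. The energy restriction was removed for $S^k$, $k\ge2$, in \cite{CKX1}. That paper also discusses the minimal time for the target $S^1$, where the equation reduces to a linear one. General compact targets were reached in \cite{CKX2}.

These large data results proceed by stabilization, so the time they require depends on the energy. The same dependence occurs for defocusing semilinear wave equations in \cite{DLZ,JL}, and Dehman, Lebeau and Zuazua \cite{DLZ} asked whether it can be avoided. For wave maps, \cite{CKX2} gives a partial answer: a uniform time exists when both states are steady, that is, when both are closed geodesics at rest. Theorem \ref{main} answers the question for all states and identifies the best time.

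Our proof uses no stabilization. Away from $\omega$ we join the forward evolution of $\Psi^0$ to the backward evolution of $\Psi^1$ by solving the equation sideways. This is a classical device in one-dimensional control, found in the work of Cirin\`a \cite{Cirina} and Li--Rao \cite{LiRao}; see also Zuazua \cite{Zuazua}. It works here for large data because of Pohlmeyer's pointwise conservation laws \cite{Pohlmeyer}.

The real difficulty lies inside $\omega$, where different large wave maps must be patched together. A cutoff in coordinates produces a force of size $|\phi_t+\phi_x||\phi_t-\phi_x|$. This is quadratic in the data and need not belong to $L^\infty_tL^2_x$. We instead cut off a \emph{parallel vector field} along the unknown map; see Proposition \ref{absorb}. The resulting force is linear in the data. After a few such steps only waves moving in one direction remain, and these can be deformed along a homotopy with no quadratic penalty.

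The result clarifies the roles of geometry and topology in this problem. Curvature causes no delay, however large the waves are. Closed geodesics, which obstruct stabilization by damping \cite{KX,CKX1}, cause none either. For simply connected targets they do not even affect the order of the cost. The fundamental group decides which states can be joined and can make it very expensive to join them, but it has no effect on the time.

Section 2 recalls the basic estimates along characteristics and then solves the absorbing problem. Section 3 uses it to fill a characteristic rectangle with prescribed values on all four sides. Section 4 assembles these pieces to prove Theorem \ref{main}, and ends with the proof of Proposition \ref{sharp}.

It remains to fix notation and quote one standard result. Functions on $\T$ are identified with periodic functions on $\R$. We use the characteristic coordinates
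\[
u=\tfrac12(t+x),\qquad v=\tfrac12(t-x),\qquad\text{so that}\qquad \partial_u=\partial_t+\partial_x,\quad\partial_v=\partial_t-\partial_x .
\]
With $D$ the Levi-Civita connection, put
\[
\tau(\phi)=\phi_{uv}-A(\phi)(\phi_u,\phi_v)=D_u\phi_v=D_v\phi_u\in T_\phi N .
\]
Then \eqref{wm} reads $\tau(\phi)=\mathbf 1_\omega\Pi(\phi)g$. Note that $|\tau(\phi)|$ is unaffected by reversing $u$, reversing $v$, or exchanging the two.

A \emph{rectangle} is a product $Q=I\times J$ of compact intervals in the $(u,v)$ plane. In Sections 2 and 3 we picture $u$ as horizontal and $v$ as vertical. The notation $X\lesssim Y$ means $X\le CY$, where $C$ may depend on $N$, $\omega$, $T$ and the side lengths of the rectangles involved, but not on the maps.

\begin{proposition}[Free wave maps; see \cite{Gu,KT,Zhou,CKX2}]\label{free}
For each $\Psi^0\in\HH$, the problem \eqref{wm}--\eqref{data} with $g=0$ has a solution in $C(\R;H^1)\cap C^1(\R;L^2)$.
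\end{proposition}

\section{Interaction of waves and an absorbing Goursat problem}

The first subsection collects familiar facts in the form we need. The second contains the absorbing construction, on which the rest of the paper depends.

\subsection{Standard estimates along characteristics}

Each left-moving characteristic crosses each right-moving one exactly once. Fubini's theorem turns this into the interaction estimate
\begin{equation}\label{interaction}
\iint|\alpha||\beta|\,du\,dv\le\|\alpha\|_{L^1_uL^\infty_v}\|\beta\|_{L^1_vL^\infty_u}.
\end{equation}
This is the simplest case of the principle behind Glimm's interaction potential \cite{Glimm}. Estimates of this kind are applied to wave maps in \cite{KT,Zhou}. The following lemma is a forced version of results in \cite{Pohlmeyer,Zhou}.

\begin{lemma}\label{basic}
Let $\phi$ be a solution with force $g\in L^\infty_tL^2_x$, and put $f=\mathbf 1_\omega\Pi(\phi)g$. Along almost every characteristic,
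\begin{equation}\label{transport}
\big|\partial_v|\phi_u|\big|\le|f|,\qquad\big|\partial_u|\phi_v|\big|\le|f| .
\end{equation}
The energy $E(t)$ of the solution satisfies
\begin{equation}\label{energyineq}
\big|\sqrt{E(t)}-\sqrt{E(t')}\big|\le|t-t'|\,\|g\|_{L^\infty_tL^2_x}.
\end{equation}
No other solution has the same initial state and the same force $g$.
\end{lemma}

\begin{proof}
The function $\phi_{uv}=A(\phi)(\phi_u,\phi_v)+f$ belongs to $L^\infty_tL^1_x$. By Duhamel's formula for the transport equation, $\phi_u$ is absolutely continuous in $v$ for almost every $u$, and similarly for $\phi_v$. Since $\phi_u$ is tangent to $N$ and $A$ is normal, $\partial_v|\phi_u|^2=2\phi_u\cdot f$. This and the symmetric identity give \eqref{transport}. Minkowski's inequality and $E=\frac14\int|\phi_u|^2+|\phi_v|^2\,dx$ then give \eqref{energyineq}.

Let $\tilde\phi$ be a second solution with force $g$, having the same state as $\phi$ at time $t_0$. Work on the triangle
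\[
\Delta=\{t_0\le t\le T,\ |x-x_0|\le\delta-(t-t_0)\},
\]
and set $X=\iint_\Delta|\phi_{uv}-\tilde\phi_{uv}|\,du\,dv$. Integration from the base shows that each of
\[
\|\phi-\tilde\phi\|_{L^\infty},\qquad\|\phi_u-\tilde\phi_u\|_{L^1_uL^\infty_v},\qquad\|\phi_v-\tilde\phi_v\|_{L^1_vL^\infty_u}
\]
is at most $X$. Extend $A(p)$ to $\R^d\times\R^d$ by composing with $\Pi(p)$. Subtracting the two equations and using \eqref{interaction}, we find
\[
X\lesssim X\Big(\|\phi_u\|_{L^1_uL^\infty_v}\|\phi_v\|_{L^1_vL^\infty_u}+\|\phi_v\|_{L^1_vL^\infty_u}+\|\tilde\phi_u\|_{L^1_uL^\infty_v}+\|g\|_{L^1(\Delta)}\Big).
\]
Integrating from the base once more, we see that the bracket is $O(\delta^{1/2})$ uniformly in $(t_0,x_0)$. Thus $X=0$ for a fixed small $\delta$, and uniqueness follows by iteration.
\end{proof}

Call a continuous map $\phi:Q\to N$ \emph{admissible} if its distributional derivatives $\phi_u,\phi_v,\phi_{uv}$ lie in $L^2(Q)$. Such a map belongs to $H^1(J;H^1(I))$. Hence $\phi_u$ is absolutely continuous in $v$ for almost every $u$, and for \emph{every} $v$ the function $\phi_u(\cdot,v)$ is the derivative of the $H^1$ curve $\phi(\cdot,v)$. The same holds with $u$ and $v$ exchanged.

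An admissible map has \emph{size at most $R$} if there are $a\in L^2(I)$ and $b\in L^2(J)$, each of norm at most $R$, with
\begin{equation}\label{size}
|\phi_u|\le a(u),\qquad|\phi_v|\le b(v),\qquad|\tau(\phi)|\le a(u)+b(v)
\end{equation}
almost everywhere. In that case the restriction of $\phi$ to any side of $Q$ has a derivative of $L^2$ norm at most $R$. Moreover the $L^2_x$ norm of $\tau(\phi)$ on each time slice is $\lesssim R$.

We will use three properties of admissible maps.

\smallskip
\noindent\emph{Gluing.} Suppose that $\phi$ is continuous on $Q$ and admissible on each cell of a finite rectangular grid. Then $\phi$ is admissible on $Q$. Indeed, $\phi\in H^1(Q)$ by continuity. The two traces of $\phi_u$ on a horizontal grid line are derivatives of the same curve, so $\partial_v\phi_u$ has no singular part. The size of $\phi$ is at most the sum of the sizes of the pieces.

\smallskip
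\noindent\emph{Continuity in time.} A map on $\R\times\T$ that is admissible on every rectangle lies in $C(\R;H^1)\cap C^1(\R;L^2)$. To see this, apply Cauchy--Schwarz to $\phi_{uv}$. It shows that $t\mapsto\phi_u(u,t-u)$ is continuous with values in $L^2_{\rm loc}(du)$, and likewise for $\phi_v$. Now use the continuity of translations in $L^2$.

\smallskip
\noindent\emph{Free solutions.} For the solutions of Proposition \ref{free}, \eqref{transport} says that $|\phi_u|$ depends only on $u$ and $|\phi_v|$ only on $v$. Therefore $|\phi_{uv}|\lesssim|\phi_u||\phi_v|$ is locally square integrable. These solutions are admissible, with size $\lesssim\sqrt{E(\Psi^0)}$, on each rectangle.

\subsection{Absorbing one family of waves}

The Goursat problem prescribes a wave map on two adjacent sides of a rectangle. We insert a factor $\chi(u)$ that scales down $\phi_v$ as it crosses the rectangle.

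\begin{proposition}\label{absorb}
Let $(u_0,v_0)$ be any corner of $Q=I\times J$. Let $p\in H^1(I;N)$ and $q\in H^1(J;N)$ satisfy $p(u_0)=q(v_0)$, and let $\chi:I\to[0,1]$ be affine with $\chi(u_0)=1$. Then there is an admissible $\phi:Q\to N$ with $\phi(\cdot,v_0)=p$ and $\phi(u_0,\cdot)=q$, such that
\begin{equation}\label{absorbbounds}
\begin{gathered}
|\phi_v|=\chi(u)|q'(v)|,\qquad|\phi_u|\le|p'(u)|+|\chi'|\,\|q'\|_{L^1},\\
|\tau(\phi)|=|\chi'|\,|q'(v)| .
\end{gathered}
\end{equation}
In particular, $\phi$ has size $\lesssim\|p'\|_{L^2}+\|q'\|_{L^2}$.
\end{proposition}

Two choices of $\chi$ will occur. If $\chi\equiv1$, we get a free wave map. If $\chi$ vanishes at the other endpoint of $I$, then $\phi$ is constant on the side opposite to $q$. Before proving the proposition, we draw a consequence from the second choice.

\begin{corollary}\label{three}
Let $h$ be a continuous map into $N$, defined on three sides of a rectangle $Q$ and of class $H^1$ on each, with $\|h'\|_{L^2}\le R$. Then $h$ has an admissible extension to $Q$ of size $\lesssim R$.
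\end{corollary}

\begin{proof}
By symmetry we may assume that the top side is the missing one. Cut $Q$ in half along a vertical line $u=u_*$. Apply Proposition \ref{absorb} to the left half from its lower left corner, and to the right half from its lower right corner, with $\chi(u_*)=0$ both times. On the cut, each map is constantly equal to the value of $h$ at the foot of the cut. So the two maps can be glued.
\end{proof}

\begin{proof}[Proof of Proposition \ref{absorb}]
After reflections and a translation, $(u_0,v_0)=(0,0)$ is the lower left corner. We look for a map $\phi$ and a vector field $\beta$ along it such that
\begin{equation}\label{system}
\phi_v=\chi(u)\beta,\qquad D_u\beta=0,\qquad\phi(u,0)=p(u),\qquad\beta(0,v)=q'(v).
\end{equation}
Put $b=|q'|$ and $a=|p'|+|\chi'|\|b\|_{L^1}$.

Since $N$ is compact, there are $r,C_0>0$ such that normal coordinates about any point have the following properties on the ball of radius $r$. Euclidean and Riemannian lengths differ by a factor of at most $2$, and the Christoffel form $\Gamma$ has norm and Lipschitz constant at most $C_0$. Fix $\varepsilon>0$ small in terms of $r$ and $C_0$. Divide $I$ and $J$ into finitely many intervals on which $a$ and $b$, respectively, have integral at most $\varepsilon$.

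We solve \eqref{system} on the resulting cells row by row, from left to right. On reaching the cell $[u_1,u_2]\times[v_1,v_2]$, we assume inductively that we have a curve $\tilde p$ on its bottom side, a curve $\tilde q$ with the same initial point on its left side, and a vector field $\tilde\beta$ along $\tilde q$, satisfying
\begin{equation}\label{induction}
|\tilde p'|\le|p'|+|\chi'|\int_0^{v_1}b,\qquad|\tilde\beta|=b,\qquad\tilde q'=\chi(u_1)\tilde\beta .
\end{equation}
The given data have these properties on the bottom and left sides of $Q$.

Use normal coordinates centered at $\tilde p(u_1)$. For a vector-valued function $G$ on the cell with $\|G\|_{L^1}\le\varepsilon$, define
\[
\beta(u,v)=\tilde\beta(v)+\int_{u_1}^uG(u',v)\,du',\qquad\phi(u,v)=\tilde p(u)+\chi(u)\int_{v_1}^v\beta(u,v')\,dv' .
\]
Then $\phi$ is continuous, equals $\tilde p$ and $\tilde q$ on the two given sides, and satisfies $\phi_v=\chi\beta$. Also
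\begin{equation}\label{phiu}
\phi_u=\tilde p'(u)+\int_{v_1}^v\big(\chi'\beta+\chi G\big)(u,v')\,dv' .
\end{equation}
Since $\int_I|\chi'|\le1$, we have, in the Euclidean norms of the chart,
\[
\|\beta\|_{L^1_vL^\infty_u}\le3\varepsilon,\qquad\|\phi_u\|_{L^1_uL^\infty_v}\le6\varepsilon,\qquad\|\phi\|_{L^\infty}\le5\varepsilon<r .
\]
In these three norms $\beta$, $\phi_u$ and $\phi$ are Lipschitz functions of $G\in L^1$, with constants $1$, $2$ and $1$. By \eqref{interaction}, the map
\[
G\longmapsto-\Gamma(\phi)(\phi_u,\beta)
\]
takes values of $L^1$ norm at most $18C_0\varepsilon^2$, and its Lipschitz constant is at most $C_0(12\varepsilon+18\varepsilon^2)$. It is therefore a contraction of the $\varepsilon$-ball of $L^1$. Let $G$ be its fixed point.

For almost every $v$, the fixed point equation says that $\beta(\cdot,v)$ is parallel along the absolutely continuous curve $\phi(\cdot,v)$. Hence $|\beta(u,v)|=b(v)$ in the Riemannian norm. For almost every $u$, formula \eqref{phiu} and the symmetry of $\Gamma$ give
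\begin{equation}\label{cancel}
D_v\phi_u=\chi'\beta+\chi G+\Gamma(\phi)(\chi\beta,\phi_u)=\chi'\beta .
\end{equation}
It follows that
\[
|\phi_u(u,v)|\le|\tilde p'(u)|+|\chi'|\int_{v_1}^vb\le|p'(u)|+|\chi'|\int_0^vb\le a(u).
\]
The values on the top and right sides of the cell thus satisfy \eqref{induction} for the neighboring cells, and the construction continues through all of $Q$.

By \eqref{cancel} we have $\tau(\phi)=\chi'\beta$, so \eqref{absorbbounds} holds. In $\R^d$ we have $|\phi_{uv}|\lesssim(|\chi'|+a(u))b(v)\in L^2$. Hence $\phi$ is admissible on each cell, and by gluing on $Q$.
\end{proof}

\section{Filling a Characteristic Rectangle}

Corollary \ref{three} needs no topological hypothesis, because the fourth side is left free. We now prescribe that side as well.

\begin{proposition}[Filling]\label{fill}
Let $Q$ be a rectangle, and let $h:\partial Q\to N$ be continuous, null-homotopic and of class $H^1$ on each side, with $\|h'\|_{L^2}\le R$. Then $h$ has an admissible extension to $Q$ of size at most $C(N,Q,R)$. If $\pi_1(N)$ is finite, the size can be taken $\lesssim1+R$.
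\end{proposition}

The plan is to absorb waves until two opposite sides are constant, and then to use a homotopy between the other two sides. We begin with a compactness statement that supplies homotopies with a bounded mixed derivative.

\begin{lemma}\label{lipschitz}
For each $\Lambda$ there is a constant $C(N,\Lambda)$ with the following property. Every null-homotopic loop $h:\partial[0,1]^2\to N$ that is $\Lambda$-Lipschitz on each side has a continuous extension $K:[0,1]^2\to N$ with
\begin{equation}\label{Kbound}
\|K_u\|_{L^\infty}+\|K_s\|_{L^\infty}+\|K_{us}\|_{L^\infty}\le C(N,\Lambda),
\end{equation}
where $(u,s)$ are the coordinates on the square.
\end{lemma}

\begin{proof}
Choose $\eta>0$ so that the nearest point projection $\rho$ onto $N$ is smooth on the $8\eta$-neighborhood of $N$. By Arzel\`a--Ascoli, finitely many loops $h_1,\dots,h_n$ of the class in question form an $\eta$-net for that class in the uniform norm. Extend each $h_i$ to a continuous map of the square into $N$, and let $F_i$ be a smooth $\R^d$-valued map uniformly within $\eta$ of this extension.

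Given $h$, choose $i$ so that $e=h-F_i$ is bounded by $2\eta$ on the boundary. Extend $e$ to the square by Coons' formula \cite{Coons},
\[
W(u,s)=(1-u)e(0,s)+u\,e(1,s)+(1-s)e(u,0)+s\,e(u,1)-B(u,s),
\]
where $B$ is the bilinear interpolant of the four corner values of $e$. Then $|W|\le6\eta$. The derivatives $W_u$, $W_s$ and $W_{us}$ are bounded in terms of $\eta$ and the Lipschitz constant of $e$. The map $F_i+W$ equals $h$ on the boundary and stays within $7\eta$ of $N$. So $K=\rho(F_i+W)$ has the required properties.
\end{proof}

The second part of the next lemma uses an idea familiar from quantitative topology (compare \cite{Gromov}). In a compact simply connected manifold, a long curve can be deformed while each of its points moves only a bounded distance.

\begin{lemma}\label{homotopy}
Let $q_0,q_1\in H^1([0,1];N)$ be homotopic with fixed endpoints, and suppose that $\|q_0'\|_{L^2},\|q_1'\|_{L^2}\le R$. There is an admissible $\phi:[0,1]^2\to N$, constant on the top side and on the bottom side, with $\phi(0,\cdot)=q_0$ and $\phi(1,\cdot)=q_1$. Its size is at most $C(N,R)$, and is $\lesssim1+R$ if $\pi_1(N)$ is finite.
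\end{lemma}

\begin{proof}
Set
\[
s(v)=\int_0^v\big(1+|q_0'|+|q_1'|\big),\qquad S=s(1)\in[1,1+2R].
\]
Then $q_i=\sigma_i\circ s$, where $\sigma_0,\sigma_1:[0,S]\to N$ are $1$-Lipschitz. Suppose we have a homotopy $K:[0,1]\times[0,S]\to N$ from $\sigma_0$ to $\sigma_1$, with fixed endpoints, for which $K_u$, $K_s$ and $K_{us}$ are bounded by some $M\ge1$. Then $\phi(u,v)=K(u,s(v))$ has the right boundary values, and
\[
|\phi_u|\le M,\qquad|\phi_v|\le Ms'(v),\qquad|\phi_{uv}|\le Ms'(v),\qquad|\tau(\phi)|\lesssim M^2s'(v).
\]
The chain rule applies here because $s$ is absolutely continuous with $s'\ge1$. Thus $\phi$ is admissible, with size $\lesssim M^2(1+R)$.

For general $N$, rescale $[0,S]$ to $[0,1]$ and apply Lemma \ref{lipschitz} with $\Lambda=1+2R$. This gives such a $K$ with $M=C(N,R)$.

Now let $\pi_1(N)$ be finite, so that the universal cover $\tilde N$ is compact. Lift $\sigma_0$ and $\sigma_1$ to paths in $\tilde N$ with the same endpoints. Divide $[0,S]$ into $\lceil S\rceil$ equal intervals, whose length lies between $\frac12$ and $1$. At each division point, join the two lifts by a minimizing geodesic parametrized by $u\in[0,1]$. At $s=0$ and $s=S$ these geodesics are constant.

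Project this configuration to $N$. The boundary of each cell is then a null-homotopic loop. After rescaling the cell to the unit square, this loop is Lipschitz on each side with constant $\max(1,\operatorname{diam}\tilde N)$. Fill the cells by Lemma \ref{lipschitz} and glue. The resulting $M$ depends only on $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fill}]
Rescale $u$ and $v$ so that $Q=[0,3]^2$, and divide $Q$ into nine unit cells.

Start with the middle cell $[1,2]\times[0,1]$ of the bottom row. Prescribe $h$ on its bottom side and the constant $h(1,0)$ on its left side. Apply Proposition \ref{absorb} with the roles of $u$ and $v$ exchanged, and with $\chi(v)=1-v$. The resulting map is constant on the top side of the cell.

Each of the other two cells in the bottom row now has prescribed values on its left, bottom and right sides. Fill these cells by Corollary \ref{three}. Treat the top row in the same way, upside down. After that, the left and right cells of the middle row each have three prescribed sides, and Corollary \ref{three} fills them too.

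We now have a continuous map on the eight outer cells, of size $\lesssim R$ on each. It is constant on the top side and on the bottom side of the central cell. On the left and right sides of that cell it gives paths $q_0,q_1$ with $\|q_i'\|_{L^2}\lesssim R$. The outer cells provide a homotopy from $h$ to the boundary loop of the central cell. That loop is therefore null-homotopic, which means that $q_0$ and $q_1$ are homotopic with fixed endpoints. Fill the central cell by Lemma \ref{homotopy} and glue.
\end{proof}

\section{Proof of Main Theorem}

Outside $\omega$ the equation must hold with no force. The following statement shows that an arbitrary past and an arbitrary future can be joined by a free wave map, provided that they are given on light cones whose vertices are timelike separated.

\begin{proposition}\label{join}
Let $(u_0,v_0)$ and $(u_1,v_1)$ be interior points of a rectangle $Q$, with $u_0<u_1$ and $v_0<v_1$. Let $\phi^0,\phi^1$ be admissible on $Q$, of size at most $R$, with $\tau(\phi^0)=\tau(\phi^1)=0$. Let $\gamma\in H^1([u_0,u_1];N)$ be a path from $\phi^0(u_0,v_0)$ to $\phi^1(u_1,v_1)$. Then there is an admissible $\Phi$ on $Q$, of size $\lesssim R+\|\gamma'\|_{L^2}$, such that $\tau(\Phi)=0$ and
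\begin{equation}\label{diagonal}
\Phi(u,v)=\begin{cases}\phi^0(u,v),&u\le u_0,\ v\le v_0,\\ \gamma(u),&u_0\le u\le u_1,\ v_0\le v\le v_1,\\ \phi^1(u,v),&u\ge u_1,\ v\ge v_1.\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
The lines $u=u_0,u_1$ and $v=v_0,v_1$ cut $Q$ into nine cells. Formula \eqref{diagonal} defines free wave maps on the three diagonal cells, and these agree at the two points where the cells touch. Four of the remaining cells have two adjacent sides on diagonal cells. Fill them by Proposition \ref{absorb} with $\chi\equiv1$, starting from the corner common to those two sides. The last two cells then have two adjacent prescribed sides, and are filled in the same way. Gluing completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In this proof points are written as $(t,x)$, and ``left'' and ``right'' refer to $x$. Let $\phi^0$ be the free solution with state $\Psi^0$ at time $0$, and $\phi^1$ the free solution with state $\Psi^1$ at time $T$. Let $\Theta:[0,T]\times\T\to N$ be a homotopy from $\phi^0(0,\cdot)$ to $\phi^1(T,\cdot)$. All choices below are made $2\pi$-periodically in $x$.

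\smallskip
\noindent\textbf{Step 1: the region where the force acts.}
Fix $\ell$ with $L(\omega)<\ell<T$. Every open interval of length $\ell$ meets $\omega$. Hence the intervals $(c-\ell/2,c+\ell/2)$ with $c\in\omega$ cover the circle. A finite subcover gives a periodic increasing sequence of points $c_j\in\omega$ with $c_{j+1}-c_j<\ell$. Put $m_j=(c_j+c_{j+1})/2$.

Choose $\delta=T/n$, with $n\ge3$ so large that the intervals $[c_j-2\delta,c_j+2\delta]$ are disjoint and contained in $\omega$, and
\[
t_0:=\ell/2+3\delta<T/2 .
\]
For $1\le k\le n-1$ define the diamond
\[
D_{j,k}=\big\{(t,x):\ |t-k\delta|+|x-c_j-(-1)^k\delta/2|\le\delta\big\}.
\]
Each diamond is a rectangle in the $(u,v)$ plane. For fixed $j$ the diamonds have disjoint interiors, and consecutive ones share a side. They form a zigzag chain
\[
Z_j=\bigcup_kD_{j,k}\subset[0,T]\times(c_j-2\delta,c_j+2\delta).
\]
The left and right boundaries of $Z_j$ are broken characteristics. They meet only at one point on $t=0$ and one point on $t=T$. Let $\Omega_j$ be the closed part of the strip $0\le t\le T$ between $Z_j$ and $Z_{j+1}$. It contains the segment $x=m_j$, and $|x-m_j|\le\ell/2+2\delta$ on it. All of these sets depend only on $\omega$ and $T$.

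\smallskip
\noindent\textbf{Step 2: the solution between the chains.}
Choose a path $\gamma_j$ from $\phi^0(t_0,m_j)$ to $\phi^1(T-t_0,m_j)$ so that the concatenation of
\begin{equation}\label{track}
\phi^0(\cdot,m_j)\big|_{[0,t_0]},\qquad\gamma_j,\qquad\phi^1(\cdot,m_j)\big|_{[T-t_0,T]}
\end{equation}
is homotopic to $\Theta(\cdot,m_j)$ with fixed endpoints. This determines the homotopy class of $\gamma_j$. We take a shortest geodesic in that class, with constant speed.

If $\pi_1(N)$ is finite, the length of $\gamma_j$ is at most $\operatorname{diam}\tilde N$. In general it is at most $C(N,\omega,T,E)$, provided $\Theta$ is chosen as follows. The pairs of homotopic loops of energy at most $E$ form a totally bounded set in the uniform metric. Take a finite net of such pairs, with spacing below the injectivity radius, and fix one homotopy for each pair in the net. Let $\Theta$ be one of these homotopies, preceded and followed by short geodesic interpolations. Then each $\Theta(\cdot,m_j)$ is homotopic with fixed endpoints to a path of length at most $C(N,\omega,T,E)$. The two outer paths in \eqref{track} have length $\lesssim\sqrt E$, by the first two bounds in \eqref{size}. This gives the claimed bound on $\gamma_j$.

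Apply Proposition \ref{join} to $\phi^0$, $\phi^1$ and $\gamma_j$, with the vertices $(t_0,m_j)$ and $(T-t_0,m_j)$, on a fixed rectangle containing $\Omega_j$. Call the result $\Phi_j$, and set $\phi=\Phi_j$ on $\Omega_j$. By \eqref{diagonal}, $\Phi_j=\phi^0$ where $t+|x-m_j|\le t_0$, and $\Phi_j=\phi^1$ where $T-t+|x-m_j|\le t_0$. Consequently
\begin{equation}\label{ends}
\phi=\phi^0\ \text{ on }\Omega_j\cap\{t\le\delta\},\qquad\phi=\phi^1\ \text{ on }\Omega_j\cap\{t\ge T-\delta\}.
\end{equation}
Along $x=m_j$ the map $\phi$ traces the path \eqref{track}.

\smallskip
\noindent\textbf{Step 3: the solution in the chains.}
Step 2 prescribes $\phi$ on $\partial Z_j$, and by \eqref{ends} these boundary values are continuous. Three sides of $D_{j,1}$ lie on $\partial Z_j$. Fill this diamond by Corollary \ref{three}. Then $D_{j,2}$ has three prescribed sides, one shared with $D_{j,1}$ and two on $\partial Z_j$, and it is filled in the same way. Continue up to $D_{j,n-2}$.

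All four sides of the last diamond $D=D_{j,n-1}$ are now prescribed. We check that this boundary loop is null-homotopic. Let $V=[0,T]\times[m_{j-1},m_j]$. The map $\phi$ is defined and continuous on $V\setminus\operatorname{int}D$. Since $D$ and $V$ are convex, motion along rays from the center of $D$ deforms $\phi|_{\partial D}$ into $\phi|_{\partial V}$. By \eqref{ends} and the choice of $\gamma_{j-1}$ and $\gamma_j$, the latter loop is homotopic to $\Theta|_{\partial V}$, which extends over $V$. We may therefore fill $D$ by Proposition \ref{fill}.

\smallskip
\noindent\textbf{Step 4: the force.}
Extend $\phi$ by $\phi^0$ for $t\le0$ and by $\phi^1$ for $t\ge T$. The extended map is continuous. In view of \eqref{ends}, every point has a neighborhood that finitely many characteristics cut into rectangles on which $\phi$ is admissible. By gluing, $\phi$ is admissible on every rectangle. Hence $\phi\in C(\R;H^1)\cap C^1(\R;L^2)$, and its states at times $0$ and $T$ are $\Psi^0$ and $\Psi^1$.

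Define $g=\tau(\phi)$. This field is tangent to $N$ and vanishes outside the chains, so $g=\mathbf 1_\omega\Pi(\phi)g$. Thus $\phi$ solves \eqref{wm}, and $g$ steers $\Psi^0$ to $\Psi^1$.

The number and shape of the rectangles used in one period depend only on $\omega$ and $T$. If $\pi_1(N)$ is finite, each $\Phi_j$ has size $\lesssim1+\sqrt E$. Corollary \ref{three} and Proposition \ref{fill} give the same bound, with a larger constant, on every diamond. The last inequality in \eqref{size} now yields \eqref{cost}. For general $N$, the same reasoning bounds all the sizes, and hence $\|g\|_{L^\infty_tL^2_x}$, by $C(N,\omega,T,E)$.
\end{proof}

We finish with the lower bounds. Part (c) rests on the well-known exponential isoperimetric behavior of Sol geometry (see \cite{Epstein}).

\begin{proof}[Proof of Proposition \ref{sharp}]
(a) Choose $x_0$ so that $[x_0-T/2,x_0+T/2]$ misses $\omega$. Suppose a force steers the constant state $(p,0)$ to $(q,0)$. No force acts on the triangle $0\le t\le T/2-|x-x_0|$, and every characteristic in this triangle reaches its base. By \eqref{transport}, $\phi\equiv p$ there. In the same way $\phi\equiv q$ on the reflection of the triangle in the line $t=T/2$. Both triangles contain $(T/2,x_0)$, so $p=q$.

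(b) This is \eqref{energyineq} with $t=0$ and $t'=T$.

(c) Give $\R^3$ the metric $e^{-2y_3}dy_1^2+e^{2y_3}dy_2^2+dy_3^2$. It is the universal Riemannian cover of a compact manifold $N$, the mapping torus of a hyperbolic automorphism of the $2$-torus.

Consider the closed curve in $\R^3$ whose projection to the $(y_1,y_2)$ plane runs once around the square $[0,e^n]^2$. It travels at height $y_3=n$ while $y_1$ changes and at height $y_3=-n$ while $y_2$ changes, and it moves vertically at the four corners. Its length is $8n+4$. Parametrize it by $\T$ with constant speed and project it to $N$. With zero velocity, this is a null-homotopic state $\Psi_n$ of energy $O(n^2)$.

Suppose $g$ steers $\Psi_n$ to a constant state. The solution lifts to a continuous $H^1$ map $y:[0,T]\times\T\to\R^3$ that starts at the curve above and ends at a point. The form $dy_1\wedge dy_2$ is the wedge product of the orthonormal forms $e^{-y_3}dy_1$ and $e^{y_3}dy_2$. Stokes' theorem and \eqref{energyineq}, with $E(T)=0$, therefore give
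\[
e^{2n}=\Big|\int_{[0,T]\times\T}y^*(dy_1\wedge dy_2)\Big|\le\int_0^T\!\!\int_\T|\phi_t||\phi_x|\,dx\,dt\le T\sup_{0\le t\le T}E(t)\le T^3\|g\|_{L^\infty_tL^2_x}^2 .
\]
This is the stated bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. \textbf{30} (1992), 1024--1065.

\bibitem{Cirina} M. Cirin\`a, \emph{Boundary controllability of nonlinear hyperbolic systems}, SIAM J. Control \textbf{7} (1969), 198--212.

\bibitem{Coons} S. A. Coons, \emph{Surfaces for computer-aided design of space forms}, Project MAC Report TR-41, MIT, 1967.

\bibitem{CKX1} J.-M. Coron, J. Krieger and S. Xiang, \emph{Global controllability and stabilization of the wave maps equation from a circle to a sphere}, arXiv preprint, 2023.

\bibitem{CKX2} J.-M. Coron, J. Krieger and S. Xiang, \emph{Wave maps from circle to Riemannian manifold: global controllability is equivalent to homotopy}, arXiv preprint, 2025.

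\bibitem{DLZ} B. Dehman, G. Lebeau and E. Zuazua, \emph{Stabilization and control for the subcritical semilinear wave equation}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{36} (2003), 525--551.

\bibitem{Epstein} D. Epstein, J. Cannon, D. Holt, S. Levy, M. Paterson and W. Thurston, \emph{Word Processing in Groups}, Jones and Bartlett, Boston, 1992.

\bibitem{Glimm} J. Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math. \textbf{18} (1965), 697--715.

\bibitem{Gromov} M. Gromov, \emph{Homotopical effects of dilatation}, J. Differential Geom. \textbf{13} (1978), 303--310.

\bibitem{Gu} C.-H. Gu, \emph{On the Cauchy problem for harmonic maps defined on two-dimensional Minkowski space}, Comm. Pure Appl. Math. \textbf{33} (1980), 727--737.

\bibitem{JL} R. Joly and C. Laurent, \emph{A note on the semiglobal controllability of the semilinear wave equation}, SIAM J. Control Optim. \textbf{52} (2014), 439--450.

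\bibitem{KT} M. Keel and T. Tao, \emph{Local and global well-posedness of wave maps on $\R^{1+1}$ for rough data}, Internat. Math. Res. Notices (1998), no. 21, 1117--1156.

\bibitem{KX} J. Krieger and S. Xiang, \emph{Semi-global controllability of a geometric wave equation}, arXiv preprint, 2022.

\bibitem{LiRao} T.-T. Li and B.-P. Rao, \emph{Exact boundary controllability for quasi-linear hyperbolic systems}, SIAM J. Control Optim. \textbf{41} (2003), 1748--1755.

\bibitem{Pohlmeyer} K. Pohlmeyer, \emph{Integrable Hamiltonian systems and interactions through quadratic constraints}, Comm. Math. Phys. \textbf{46} (1976), 207--221.

\bibitem{Zhou} Y. Zhou, \emph{Uniqueness of weak solutions of $1+1$ dimensional wave maps}, Math. Z. \textbf{232} (1999), 707--719.

\bibitem{Zuazua} E. Zuazua, \emph{Exact controllability for semilinear wave equations in one space dimension}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{10} (1993), 109--129.

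\end{thebibliography}

\end{document}
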